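\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=3cm]{geometry}

\title{Fiber-full toric degenerations of Calabi--Yau rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\newtheorem{notations}[definition]{Notations}
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem*{maintheorem*}{Main Theorem}
\newtheorem*{theorem*}{Theorem}

\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\mm}{\mathfrak m}
\newcommand{\cO}{\mathcal O}
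\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\init}{in}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dlog}{dlog}
\newcommand{\tbs}[1]{\textsl{\textbf{#1}}}

\begin{document}

\begin{abstract}
Let $R$ be the section ring of an ample line bundle on a complex log canonical Calabi--Yau pair of coregularity zero. We prove that $R$ has a fiber-full Gr\"obner degeneration to a reduced binomial ring, which defines a semi-log canonical union of toric varieties. The same degeneration works for all unions of log canonical centers and preserves the Hilbert functions of their local cohomology. When the boundary is empty and the canonical class is trivial, the hypothesis is also necessary for a Du Bois toric degeneration. As an application, every maximally degenerate one-parameter family of polarized Calabi--Yau manifolds, in any dimension, has after base change a limit which is a union of toric varieties.
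\end{abstract}

\maketitle

\section{Introduction}

We work over $\C$. A graded ring is a finitely generated $\N$-graded algebra with degree zero part $\C$. We write $S$ for a graded polynomial ring, whose variables may have any positive degrees, and $\mm$ for its irrelevant ideal. For a homogeneous ideal $I\subseteq S$ and a weight vector $w$, the initial ideal is $\init_w(I)$ and the homogenization is $\hom_w(I)\subseteq S[t]$. Toric varieties need not be normal, and monomials count as binomials.

Conca and Varbaro \cite{CV} proved that passing to a square-free initial ideal does not change the Hilbert functions of local cohomology. The reason, in the language of Varbaro and Yu \cite{Yu}, is that $M=S[t]/\hom_w(I)$ is \tbs{fiber-full}, which amounts to the flatness over $\C[t]$ of all the modules $\Ext^i_{S[t]}(M,S[t])$. This holds as soon as the special fiber is Du Bois \cite{KK20,CV}. All these results start from a good special fiber and leave open when there is one.

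Often there is none. A conjecture of Constantinescu, De Negri and Varbaro \cite{CDV}, proved for curves in \cite{HTVW} and by Hodge theory in \cite{Ram}, rules out a square-free initial ideal for every smooth Calabi--Yau variety. On the other hand, Knutson \cite{Knu} obtains many square-free initial ideals from one very singular anticanonical divisor, given by a polynomial whose leading term is the product of the variables. De Stefani, Ma and Varbaro \cite{DMV} ask how the existence of square-free initial ideals is related to singularities. The following class contains both extremes; we use the terminology of \cite{Kol13}.

\begin{definition}\label{cy}
Let $R$ be a normal graded domain and let $B$ be an effective $\Q$-divisor on $\Spec R$. We say that $(R,B)$ is \tbs{Calabi--Yau} if it is log canonical (lc) and, for some $m\ge1$, there is a rational $m$-canonical form $\Omega$, homogeneous of degree zero, with $\dv\Omega=-mB$. Its \tbs{coregularity} is the smallest dimension of a stratum of a dlt model.
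\end{definition}

The main example is $R=\bigoplus_jH^0(X,L^j)$, where $(X,D)$ is a projective lc pair with $K_X+D\sim_\Q0$ and $L$ is ample. The coregularity is $\dim X$ if $X$ is smooth and $D=0$. It is zero if, on a log resolution, $\dim X$ divisors of discrepancy $-1$ meet at a point. For instance, the general member of most families of smooth Fano threefolds has a boundary of coregularity zero \cite{ALP}.

Which Calabi--Yau rings have a fiber-full Gr\"obner degeneration to a combinatorial object? Our main theorem gives a sufficient condition which makes no reference to equations or coordinates.

\begin{maintheorem*}[cf. Theorem~\ref{main}]
Let $(R,B)$ be Calabi--Yau of coregularity zero. There are a graded presentation $R=S/I$ and a weight vector $w$ such that:
\begin{enumerate}
\item[$1)$] $\init_w(I)$ defines a union of toric varieties which, with a suitable boundary, is a semi-log canonical Calabi--Yau pair.
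\item[$2)$] If $J=I$, or if $J\supseteq I$ is the ideal of a union of lc centers, then $\init_w(J)$ is a radical binomial ideal, $S[t]/\hom_w(J)$ is fiber-full, and
$$\dim_\C H^i_\mm(S/J)_j=\dim_\C H^i_\mm(S/\init_w(J))_j\quad\text{for all }i,j.$$
\end{enumerate}
\end{maintheorem*}

In coregularity $c$ we obtain a fiber-full degeneration whose components carry torus actions of complexity at most $c$.

One cannot simply use an lc valuation of maximal rank, since its graded ring may fail to be finitely generated, already for the plane with a nodal cubic \cite{LXZ}. We enlarge the torus one dimension at a time instead. The intermediate rings are reducible and not normal, and each step creates new components, so the process is only sure to end if a single filtration lowers the complexity on all components at once. Constructing this filtration, in Lemma~\ref{key}, is the main difficulty. Section 2 leads to that lemma and to the main theorem.

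Section 3 contains three applications. The first is a converse.

\begin{theorem*}[cf. Theorem~\ref{converse}]
Let $R$ be a normal graded domain of dimension at least two with $\omega_R\cong R$ as graded modules. Then $R$ has a Gr\"obner degeneration to a Du Bois union of toric varieties if and only if $R$ is log canonical of coregularity zero.
\end{theorem*}

The second concerns families which are not isotrivial.

\begin{theorem*}[cf. Theorem~\ref{families}]
A maximally degenerate one-parameter family of polarized Calabi--Yau manifolds has, after a finite base change, a polarized model whose special fiber is a reduced union of toric varieties glued along orbit closures. The affine cone over this fiber is semi-log canonical with trivial canonical sheaf.
\end{theorem*}

Degenerations with such a special fiber are the input of the mirror symmetry program of Gross and Siebert \cite{GS}, where they are expected to exist at every maximal degeneration. Their notion also asks for the total space to be locally toric outside a small set, and we do not address that condition.

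The third application (Theorem~\ref{sqfree}) replaces ``binomial'' by ``square-free monomial'' when the toric components are normal, and for surfaces with $m=1$. We do not obtain a square-free initial ideal in general; see Example~\ref{twisted}.

Toric limits were known for abelian varieties \cite{Ale}, for surfaces \cite{GHK,ABB} and for many cluster varieties \cite{GHKK}. The principle that finitely many lc places give a finitely generated Calabi--Yau degeneration, which is the content of Lemmas~\ref{mmp}, \ref{rees} and \ref{slc}, comes from K-stability \cite{BLX,ABB}. The closest work we know is that of Blum and Liu \cite{BL}, who use such degenerations to construct bases compatible with all lc places. Lemma~\ref{subdivide} adapts the classical degeneration attached to a subdivision \cite{KKMS,Stu,Ale}. To our knowledge, Lemma~\ref{key} and the existence of toric limits in arbitrary dimension are new.

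\section{Definition and properties of log canonical filtrations}

In this section we describe a class of filtrations under which unions of lc centers degenerate to unions of lc centers, and then use them to enlarge a torus action.

\begin{notations}\label{facts}
Let $T$ be a torus. A \tbs{Calabi--Yau $T$-pair} is a normal affine $T$-variety $Y=\Spec R$ with an effective $\Q$-divisor $B$ such that $(Y,B)$ is lc, together with a $T$-invariant rational $m$-canonical form $\Omega$ with $\dv\Omega=-mB$.

A valuation is \tbs{divisorial} if it is a nonnegative rational multiple of the order along a prime divisor on some model; this includes the trivial valuation. The restriction of a divisorial valuation to a subfield containing $\C$ is divisorial. An \tbs{lc place} is a divisorial valuation which is nonnegative on $R$ and has log discrepancy zero. A \tbs{center} is the center on $Y$ of an lc place; in particular $Y$ is a center. Unions of centers have the reduced structure, and $\overline V$ is the normalization of $V$.

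A \tbs{dlt model} is a projective crepant birational morphism $(Y',B')\to(Y,B)$ from a dlt pair such that all exceptional divisors have coefficient one in $B'$. Its \tbs{strata} are $Y'$ and the components of the intersections of components of $\lfloor B'\rfloor$. We use the following known results, where slc stands for semi-log canonical.
\begin{enumerate}
\item[(F1)] There is a dlt model on which any given finite set of nontrivial lc places appear as divisors. A dlt model is simple normal crossing at the generic point of every stratum. A stratum $E$ is normal and carries a dlt pair $(E,B_E)$ with $K_E+B_E\sim_\Q0$, whose strata are the strata contained in $E$. The centers are the images of the strata \cite[1.34, 1.38, 4.16, 4.19]{Kol13}. The quasi-monomial valuations of log discrepancy zero centered on $Y$ are the monomial valuations at the strata.
\item[(F2)] A union of centers is Du Bois \cite[Theorem 1.4]{KK10}, hence seminormal. The scheme-theoretic intersection of two unions of centers is reduced and is a union of centers. A center is normal outside the centers it properly contains. See \cite[Theorem 9.1]{Fuj} and \cite[7.8]{Kol13}.
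\item[(F3)] If the images of two strata $E$ and $E'$ meet, then $E$ contains a stratum of dimension at most $\dim E'$ \cite[4.40]{Kol13}.
\item[(F4)] Let $E$ be a stratum and let $E\to V'\to Y$ be the Stein factorization. Every component of the preimage in $V'$ of a center is the image of a stratum contained in $E$ \cite[4.42]{Kol13}.
\item[(F5)] Let $(E,\Delta+\Theta)$ be a $\Q$-factorial lc pair, projective over an affine variety, with $\Delta,\Theta$ effective $\Q$-divisors and $K_E+\Delta+\Theta\sim_\Q0$. If $K_E+\Delta$ is $\Q$-linearly equivalent to an effective divisor, then $(E,\Delta)$ has a good minimal model. In particular its log canonical ring is finitely generated \cite[Theorem 1.1]{Bir}, \cite{HX}.
\item[(F6)] If $(X,\Delta+H)$ is slc and $H$ is the divisor of a regular function, then $(H,\Delta|_H)$ is slc and $(K_X+\Delta+H)|_H=K_H+\Delta|_H$ through the residue \cite[2.3]{Kol23}.
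\end{enumerate}
\end{notations}

\begin{remark}\label{twist}
Write $R=\bigoplus_\chi R_\chi$ for the weight decomposition. The lc places are monomial on an equivariant log resolution, so they are \tbs{invariant}: $v(\sum f_\chi)=\min v(f_\chi)$. Let $v$ be an invariant valuation or semivaluation and let $\xi$ be a rational linear form on the characters. The \tbs{twist} $v+\xi$ is the invariant (semi)valuation with value $v(f)+\xi(\chi)$ on $f\in R_\chi$.

The field $\C(Y)$ is purely transcendental over $\C(Y)^T$, on eigenfunctions $z_1,\dots,z_r$ with independent weights, and
$$\Omega=\Omega_0\wedge(\dlog z_1\wedge\dots\wedge\dlog z_r)^{\otimes m}$$
for a form $\Omega_0$ of $\C(Y)^T$. An invariant valuation is monomial in the $z_i$ over its restriction to $\C(Y)^T$. So its log discrepancy equals that of the restriction, computed with $\Omega_0$. In particular, a twist of an lc place is an lc place whenever it is nonnegative on $R$.
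\end{remark}

The minimal model program enters through the next lemma.

\begin{lemma}\label{mmp}
Let $(E,B_E)$ be a dlt pair, projective over an affine variety, with $K_E+B_E\sim_\Q0$. Let $t\neq0$ be a regular function whose zeros lie in $\lfloor B_E\rfloor$, and let $G$ be a union of components of $\{t=0\}$. Then $\cO(E\setminus G)$ is finitely generated.
\end{lemma}

\begin{proof}
We may pass to a small $\Q$-factorialization \cite[1.37]{Kol13}. For a small rational $\varepsilon>0$, the divisors $\Theta=\varepsilon(\dv t-G)$ and $\Delta=B_E-\Theta$ are effective, and $K_E+\Delta\sim_\Q\varepsilon G$. By (F5), the ring $\bigoplus_jH^0(E,jeG)$ is finitely generated for some $e>0$. It surjects onto $\cO(E\setminus G)$.
\end{proof}

For a valuation $v$ put $\hat v(\sum f_jt^j)=\min(v(f_j)+j)$. If $X$ is a normal affine variety and $\Xi$ is a finite set of integer valued valuations of $\C(X)$, put
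$$\cR(X,\Xi)=\{x\in\cO(X)[t^{\pm1}]:\hat v(x)\ge0\text{ for all }v\in\Xi\}.$$
This is the extended Rees algebra of the filtration $f\mapsto\min_{v\in\Xi}v(f)$. Multiplying all valuations by a positive integer $e$ amounts to the base change $t\mapsto t^e$. Whenever finitely many divisorial valuations are in use, we rescale all of them in this way to make them integer valued.

\begin{definition}
A \tbs{log canonical filtration} of $R$ is a function $\cF=\min_{v\in\Xi}v$, where $\Xi$ is a nonempty finite set of lc places. We write $\cR=\cR(Y,\Xi)$ and $\cY=\Spec\cR$. For a union of centers $W$, let $\cR_W$ be the image of $\cR$ in $\cO(W)[t^{\pm1}]$, and put
$$\cW=\Spec\cR_W,\qquad W_0=\Spec\cR_W/(t).$$
Thus $\cO(W_0)$ is the graded ring of the filtration induced on $\cO(W)$.
\end{definition}

\begin{lemma}\label{rees}
The algebra $\cR$ is finitely generated, and $\cY$ with the form $\Omega\wedge(\dlog t)^{\otimes m}$ is a Calabi--Yau $(T\times\Gm)$-pair. Its lc places restrict to lc places of $Y$. For every union of centers $W$, the schemes $\cW$ and $W_0$ are reduced and are unions of centers of $\cY$.
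\end{lemma}

\begin{proof}
The form defines the lc pair $(Y\times\A^1,B\times\A^1+Y\times0)$. By Remark~\ref{twist}, each $\hat v$ with $v\in\Xi$ is an lc place of this pair, and its lc places restrict to lc places of $Y$. Take a dlt model $E$ on which the $\hat v$ are divisors, and let $G$ be the union of the other components of $\{t=0\}$. Then $\cR=\cO(E\setminus G)$, so $\cR$ is normal, and finitely generated by Lemma~\ref{mmp}.

The valuation of a height one prime of $\cR$ containing $t$ is one of the $\hat v$. So $\dv t$ is reduced on $\cY$, and the form has divisor $-m(\overline{B\times\Gm}+\dv t)$. The birational morphism $\cY\to Y\times\A^1$ is crepant, hence this pair is lc. Now $\{t=0\}$ and $\cW$, which is the closure of $W\times\Gm$, are unions of centers, and (F2) applies to their intersection.
\end{proof}

\begin{notations}\label{setup}
From now on we assume that some $T$-fixed point $o\in Y$ is a center and lies on every center. The second condition is harmless: the centers which miss $o$ are removed by inverting a $T$-invariant function which does not vanish at $o$. We fix an integer $c$ such that some stratum of dimension at most $c$ maps to $o$.

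Let $V$ be a center. Since $\cF(f)=0$ when $f(o)\ne0$, the divisor $V_0$ is not empty. It is reduced, so $\cV$ is regular at its generic points. The order along a component of $V_0$ is invariant and has value $1$ on $t$. Hence it is $\hat u$ for an invariant valuation $u$ of $\C(V)$. We call these $u$ the \tbs{Rees valuations} of $\cF$ on $V$. If $U$ is the set they form, then the normalization of $\cR_V$ is $\cR(\overline V,U)$. As $V_0$ is reduced, the filtration induced on $\cO(V)$ is $\min_{u\in U}u$.

The \tbs{complexity} of $V$ is the transcendence degree of $\C(V)^T$. An invariant valuation of $\C(V)$ is \tbs{toric} if it is trivial on $\C(V)^T$, that is, if its value on an eigenfunction depends only on the weight. On the component of $V_0$ attached to $u$, an invariant rational function is the residue of a quotient of two eigenfunctions with the same weight and the same value. So the complexity of this component is at most that of $V$, and it is strictly smaller if $u$ is not toric.
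\end{notations}

We have to recognize the valuations on a center which come from $Y$.

\begin{definition}\label{lcval}
A semivaluation $u\colon R\to\Q_{\ge0}\cup\{\infty\}$ is \tbs{lc} if, for every finite set $F\subseteq R$ and every $\lambda\in\N$, there is an lc place $v\le u$ with $v(f)\ge\min\{u(f),\lambda\}$ for all $f\in F$. An \tbs{lc valuation of a center $V$} is a divisorial valuation of $\C(V)$ which induces an lc semivaluation of $R$.

For semivaluations on a ring, we write $u_k\nearrow u$ if $u_k\le u$ and, for each $f$ and $\lambda$, we have $u_k(f)\ge\min\{u(f),\lambda\}$ for $k\gg0$.
\end{definition}

\begin{remark}\label{monomial}
The lc semivaluations are invariant and are closed under the limits $\nearrow$. They are also closed under twists which are nonnegative on $R$. To see this, enlarge $F$ by the homogeneous components of its elements and by homogeneous generators of $R$, and twist the corresponding lc place $v$.

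Let $E_1\subseteq E$ be strata of a dlt model of $Y$ such that $E$ maps onto $V$, or strata of a dlt model of $\cY$ such that $E$ maps onto $\cV$. Then a monomial valuation of $E$ at $E_1$ with nonnegative rational weights restricts to an lc valuation of $V$. Indeed, it is approximated by the monomial valuations which give a large weight to the boundary divisors containing $E$.
\end{remark}

\begin{lemma}\label{approx}
Let $\cF$ be a log canonical filtration, let $V$ be a center, and let $\partial V$ be the union of the centers properly contained in $V$.
\begin{enumerate}
\item[$1)$] The Rees valuations of $\cF$ on $V$ are lc valuations of $V$.
\item[$2)$] Let $Z$ be a component of the preimage of $\partial V$ in $\overline V$. Its image $V_1$ is a center. Let $u$ be an extension to $\C(Z)$ of a Rees valuation on $V_1$, regarded as a semivaluation of $\cO(\overline V)$. Then there are lc valuations $u_k$ of $V$ with $u_k\nearrow u$ on $\cO(\overline V)$.
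\end{enumerate}
\end{lemma}

\begin{proof}
Take a dlt model of $\cY$ and a stratum $E$ which maps onto $\cV$. On this model $\{t=0\}$ is a union of boundary divisors of coefficient one, so its intersection with a stratum is a union of strata. Every component of $V_0$ is dominated by a component of $E\cap\{t=0\}$, and 1) follows from Remark~\ref{monomial}.

For 2), let $\cZ$ be the closure of $Z\times\Gm$ in $\overline\cV$. By (F4), some stratum $E_1\subseteq E$ maps onto $\cZ$. In particular $V_1$ is a center. The valuation $\hat u$ corresponds to a component of $\{t=0\}$ in $\overline\cZ$, and this component is dominated by a component $E_2$ of $E_1\cap\{t=0\}$. Thus $u$ is the restriction of $q\cdot\operatorname{ord}_{E_2}$, computed on $E_1$, for some rational $q>0$.

Consider the monomial valuation of $E$ at $E_2$ with weight $k$ on the boundary divisors containing $E_1$ and weight $q$ on the remaining one. Its restriction $u_k$ to $\C(V)$ is an lc valuation. The elements of $\cO(\overline V)$ are regular on $E$, so $u_k\nearrow u$.
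\end{proof}

On a center which is not normal, a minimum of lc valuations need not have a finitely generated Rees algebra. On the normalization it does.

\begin{lemma}\label{fg}
Let $\Xi_V$ be a nonempty finite set of lc valuations of a center $V$. Then $\cR(\overline V,\Xi_V)$ is finitely generated.
\end{lemma}

\begin{proof}
Discard the redundant members of $\Xi_V$. Then for each $u\in\Xi_V$ there is $f_u\in\cO(\overline V)$ with $u(f_u)<u'(f_u)$ for all other $u'\in\Xi_V$. Multiplying a high power of $f_u$ by a nonzero element of the conductor, we may take $f_u\in\cO(V)$. Since $u$ is divisorial, there are $d=\dim V$ elements $g_{u,i}\in\cO(V)$ whose initial forms in $\operatorname{gr}_u\cO(V)$ are algebraically independent. For $e\gg0$, the minimum over $\Xi_V$ is attained by $u$ on $f_u$ and on all $f_u^eg_{u,i}$.

Lift all these elements, for all $u$, to a finite set $F\subseteq R$. For each $u$ choose an lc place $v_u\le u$ which agrees with $u$ on $F$, and put $\cF=\min_uv_u$. Sending $ft^{-\lambda}$ to the class of $f$ in degree $\lambda$ defines a map $\cR_V\to\operatorname{gr}_u\cO(V)$. It kills $t$, and its image has transcendence degree $d$. Its kernel is the center of $\hat u$, which therefore has height one. So every $u\in\Xi_V$ is a Rees valuation of $\cF$ on $V$, and
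$$\cR(\overline V,\Xi_V)=\cO(\overline\cV\setminus D),$$
where $D$ is the union of the other components of $\{t=0\}$.

Let $E$ be a stratum of a dlt model of $\cY$ which maps onto $\cV$. Let $G$ be the union of the components of $E\cap\{t=0\}$ which do not dominate a divisor attached to $\Xi_V$. By Lemma~\ref{mmp}, $\cO(E\setminus G)$ is finitely generated. If $E\to\cV'\to\overline\cV$ is the Stein factorization, this ring consists of the elements of $\cO(\cV')[t^{-1}]$ which are regular along all divisors lying over those attached to $\Xi_V$. Hence it is the integral closure of $\cO(\overline\cV\setminus D)$ in $\C(\cV')$. We conclude by the Artin--Tate lemma.
\end{proof}

\begin{definition}
A center is \tbs{exhausted} if all its lc valuations are toric.
\end{definition}

\begin{lemma}\label{exhausted}
Let $V$ be an exhausted center.
\begin{enumerate}
\item[$1)$] Every lc semivaluation whose kernel is the ideal of $V$ is toric on $V$.
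\item[$2)$] The complexity of $V$ is at most $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
1) Let $u$ be such a semivaluation, and let $f,f'\in\cO(V)$ be nonzero of the same weight. Choose an lc place $v\le u$ which agrees with $u$ on lifts of $f$ and $f'$. The filtration induced by $v$ on $\cO(V)$ then has the values $u(f)$ and $u(f')$ on these elements. It is the minimum of its Rees valuations, which are toric by Lemma~\ref{approx}. So $u(f)=u(f')$.

2) Let $E$ be a stratum which maps onto $V$. By (F3) it contains a stratum $E_1$ of dimension at most $c$. The monomial valuations of $E$ at $E_1$ with rational weights are trivial on $\C(V)^T$ by Remark~\ref{monomial}. By continuity in the weights, so is one with positive $\Q$-linearly independent weights. Its residue field is $\C(E_1)$, so $\C(V)^T$ embeds in $\C(E_1)$.
\end{proof}

We can now prove the crucial lemma. The filtration is built from the smallest centers upwards. On each new center we keep only valuations which are very close to those already chosen on its boundary, and this is what makes the Rees algebra descend from the normalization.

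\begin{lemma}\label{key}
There is a log canonical filtration such that, on every center which is not exhausted, no Rees valuation is toric.
\end{lemma}

\begin{proof}
Order the centers by increasing dimension and start with the trivial filtration. Suppose that $\cF$ has the required property on the centers preceding $V$, and let $W$ be their union. We construct a filtration which has the same Rees valuations as $\cF$ on these centers and has the property on $V$ as well.

We may assume that $V$ is not exhausted. Then $V\ne o$, so $\partial V=V\cap W$ is not empty. Let $U$ be the finite set of all the semivaluations $u$ of $\cO(\overline V)$ which occur in Lemma~\ref{approx}, part 2).

\smallskip
\emph{Step 1. For each $u\in U$, the $u_k$ with $u_k\nearrow u$ can be chosen not toric.}

Let $Z$, $V_1$ and $u_k$ be as in Lemma~\ref{approx}. If infinitely many $u_k$ are not toric, we pass to a subsequence. Otherwise we may assume that each $u_k$ is given by a linear form $\xi_k$ on the weights. Then the value of $u$ on an eigenfunction in $\cO(\overline V)$ depends only on its weight. Let $\Lambda$ be the set of weights on which this value is finite, so that
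$$\cO(Z)=\bigoplus_{\chi\in\Lambda}\cO(\overline V)_\chi.$$
The Rees valuation on $V_1$ below $u$ is toric. By the inductive hypothesis, $V_1$ is exhausted.

Choose an lc valuation $\nu$ of $V$ which is not toric. The twists $\nu+\xi_k$ are lc valuations of $V$. They converge, in the sense of $\nearrow$, to the semivaluation with value $\nu(f)+u(f)$ on eigenfunctions, whose kernel is the ideal of $Z$. By Lemma~\ref{exhausted} this limit is toric on $V_1$. It is then toric on $Z$, because $\C(Z)^T$ is algebraic over $\C(V_1)^T$. Hence there is a linear form $\eta$ such that $\nu(f)=\eta(\chi)$ for all nonzero $f$ of weight $\chi\in\Lambda$.

The twist $\nu-\eta+\xi_k$ agrees with $u_k$ in the weights of $\Lambda$ and tends to infinity in the other weights. So $\nu-\eta+\xi_k\nearrow u$. For $k\gg0$ it is nonnegative, hence an lc valuation of $V$, and it is not toric.

\smallskip
\emph{Step 2. A finitely generated Rees algebra on $V$.}

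Let $g_it^{-a_i}$ be finitely many generators of $\cR$. Every $u\in U$ satisfies $u(g_i)\ge a_i$. By Step 1 we may choose for it an lc valuation $u'\le u$ of $V$ which is not toric and satisfies the same inequalities. Put
$$\Xi_V=\{u':u\in U\},\qquad\cH=\cR(\overline V,\Xi_V).$$
Then $\cR_V\subseteq\cH$, and $\cH$ is finitely generated by Lemma~\ref{fg}.

Let $I_W\subseteq R$ be the ideal of $W$, and let $\mathfrak a$ be the product of $I_W$ with the conductor of $\overline V\to V$. It is an ideal of $\cO(\overline V)$ contained in $I_W\cO(V)$. By (F2), its zero set is the preimage of $\partial V$. Put $\cI=\cH\cap\mathfrak a[t^{\pm1}]$. We claim that $\cH$ is integral over its subring $\cR_V+\cI$.

Let $x=ft^{-\lambda}\in\cH$. Then $u(f)\ge u'(f)\ge\lambda$ for all $u\in U$. Let $Z$ be a component of the zero set of $\mathfrak a$, and let $\cZ$ be the closure of $Z\times\Gm$ in $\overline\cV$. The components of $\{t=0\}$ in $\overline\cZ$ all correspond to valuations $\hat u$ with $u\in U$. So the restriction of $x$ to $Z\times\Gm$ is regular on $\overline\cZ$, and hence integral over $\cR_V$. Multiply the resulting monic equations over all $Z$ and take a high power. This gives a monic polynomial $p$ over $\cR_V$ with $p(x)\in\cI$, which proves the claim.

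By the Artin--Tate lemma, $\cR_V+\cI$ is finitely generated. So it is generated over $\cR_V$ by the images of finitely many elements $h_jt^{-b_j}$ with $h_j\in I_W$.

\smallskip
\emph{Step 3. Lifting to $Y$.}

Let $U'$ consist of $\Xi_V$ and of the Rees valuations of $\cF$ on the centers in $W$. Each $u\in U'$ is an lc semivaluation of $R$ with
$$u(g_i)\ge a_i,\qquad u(h_j)\ge b_j\qquad\text{for all }i,j.$$
Choose an lc place $v_u\le u$ satisfying the same inequalities, and let $\cR'$ be the Rees algebra of $\min_{u\in U'}v_u$. Then
$$\cR_V+\cI\subseteq\cR'_V\subseteq\cH,$$
so $\cH$ is the normalization of $\cR'_V$. The new Rees valuations on $V$ therefore belong to $\Xi_V$ and are not toric. In the same way, for a center $V_1\subseteq W$, the ring $\cR'_{V_1}$ lies between $\cR_{V_1}$ and its normalization. So the Rees valuations on $V_1$ are unchanged.
\end{proof}

Next we keep track of the canonical class. Call a union of centers $W$ a \tbs{Calabi--Yau fiber} if the following hold:
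\begin{itemize}
\item there is an slc pair $(W,B_W)$ with a $T$-invariant generator $\Omega_W$ of $\omega_W^{[m]}(mB_W)$;
\item each component of $W$ is the birational image of a stratum, on which $\Omega_W$ is the Poincar\'e residue of $\Omega$ up to sign.
\end{itemize}
The second condition does not depend on the dlt model \cite[4.45]{Kol13}. For example, $Y$ itself is a Calabi--Yau fiber.

\begin{lemma}\label{slc}
If $W$ is a Calabi--Yau fiber in $Y$, then $W_0$ is one in $\cY$, for every log canonical filtration. If $B_W=0$, then $B_{W_0}=0$.
\end{lemma}

\begin{proof}
Outside the reduced Cartier divisor $W_0$, the scheme $\cW$ is $W\times\Gm$. So it satisfies $(S_2)$ and is regular at the generic points of $W_0$; hence it is demi-normal. Let $V$ be a component of $W$. Working over $t\ne0$, we see that some stratum $E$ is birational to $\cV$, with residue $\pm\Omega_W\wedge(\dlog t)^{\otimes m}$. Each component of $V_0$ is birational to a component of $E\cap\{t=0\}$, which is a stratum. So this form has a pole of order $m$ along every component of $W_0$.

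The form therefore defines the pair $(\cW,\overline{B_W\times\Gm}+W_0)$. This pair is slc, since its normalization has a crepant birational morphism to that of $(W\times\A^1,B_W\times\A^1+W\times0)$. Now take the residue along $W_0$ and apply (F6).
\end{proof}

The last ingredient is combinatorial.

\begin{lemma}\label{subdivide}
Let $W$ be a reduced affine $T$-scheme with finitely many orbits, such that a one-parameter subgroup of $T$ makes $\cO(W)$ a graded ring. Suppose that any two unions of orbit closures have reduced intersection. Then $\cO(W)$ has a filtration, the minimum of finitely many nonnegative toric valuations of the components, with these properties:
\begin{enumerate}
\item[$1)$] Its graded ring is finitely generated and has a basis of eigenfunctions in which the product of two elements is a scalar multiple of a third. The initial ideal of a union of orbit closures is spanned by part of this basis.
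\item[$2)$] If the components of $W$ are normal, the graded ring is a Stanley--Reisner ring with its monomial basis.
\end{enumerate}
\end{lemma}

\begin{proof}
For an orbit closure $V$, let $\Gamma_V$ be the monoid of weights of $\cO(V)$ and let $\sigma_V$ be the cone it spans. The faces of $\sigma_V$ correspond to the orbit closures in $V$. Glue the cones along these faces to an abstract cone complex $\Sigma$, and let $\Gamma\subseteq|\Sigma|$ be the union of the $\Gamma_V$.

Let $p\in\Gamma$ lie in the relative interior of $\sigma_V$. The monomial of weight $p$ on $V$ vanishes on the smaller orbits. By the hypothesis on intersections, it extends to an eigenfunction $\theta_p$ on $W$ which vanishes on all orbit closures not containing $V$. On any orbit closure $V'$, the function $\theta_p$ is a nonzero monomial if $p\in\sigma_{V'}$, and is zero otherwise. Restricting to orbit closures of increasing dimension shows that the $\theta_p$ form a basis, and that the ideal of a union of orbit closures is spanned by some of them. It also shows that $\theta_r$ occurs in $\theta_p\theta_q$ exactly when $r=p+q$ in a cone containing $p$ and $q$.

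Let $\Sigma'$ be a projective subdivision of $\Sigma$ which is a simplicial complex, for instance a barycentric subdivision \cite{KKMS}. So there is a rational piecewise linear function $\psi$ on $|\Sigma|$, concave on each $\sigma_V$, whose domains of linearity are the cones of $\Sigma'$. On $\sigma_V$ it is a minimum of linear forms, and these are nonnegative after adding to $\psi$ a multiple of the degree. View them as toric valuations. Their minimum over all components is the filtration
$$\sum c_p\theta_p\longmapsto\min\{\psi(p):c_p\ne0\}.$$
In its graded ring, $\theta_p\theta_q=0$ unless $p$ and $q$ lie in a common cone of $\Sigma'$. In that case the smallest such cone is unique, and $\theta_p\theta_q$ is a nonzero multiple of $\theta_{p+q}$. The intersection of $\Gamma$ with a cone of $\Sigma'$ is a finitely generated monoid. This proves 1).

If the components are normal, $\Gamma$ is the set of lattice points of an integral structure on $\Sigma$, and $\Sigma'$ can be taken unimodular \cite{KKMS}. The graded ring is then the Stanley--Reisner ring of $\Sigma'$.
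\end{proof}

\begin{proposition}\label{general}
In the situation of Notations~\ref{setup}, let $W$ be a union of centers such that a one-parameter subgroup of $T$ makes $\cO(W)$ a graded ring. There are a graded presentation $\cO(W)=S/I$, a weight vector $w$, and a Calabi--Yau pair $Y^*$ for a larger torus, such that:
\begin{enumerate}
\item[$1)$] For the ideal $J\supseteq I$ of any union of centers in $W$, the scheme $\Spec S/\init_w(J)$ is a reduced union of centers of $Y^*$.
\item[$2)$] The components of $W^*=\Spec S/\init_w(I)$ have complexity at most $c$.
\item[$3)$] If $W$ is a Calabi--Yau fiber, so is $W^*$, and $B_{W^*}=0$ if $B_W=0$.
\item[$4)$] If $c=0$, all the $\init_w(J)$ are binomial, and every orbit closure in $W^*$ is a center.
\end{enumerate}
\end{proposition}

\begin{proof}
We first check that $(\cY,W_0)$ satisfies the hypotheses again, with the same $c$, for every log canonical filtration. The ring $\cO(W_0)$ is graded; let $o'$ be its vertex. Take a stratum of dimension at most $c$ over $o$ and a monomial valuation at it with positive $\Q$-linearly independent weights. Extend it by giving $t$ a small positive weight independent of the others. The extension has log discrepancy zero, and its residue field has transcendence degree at most $c$. It is positive on $t$ and on the ideal of $o$. It is also positive on the generators $gt^{-a}$ of $\cR$ with $a>0$, because such a $g$ vanishes at $o$. So it is centered at $o'$, and by (F1) its center on a dlt model of $\cY$ is a stratum of dimension at most $c$. Removing the centers which miss $o'$ does not affect $W_0$, on which invariant functions are constant.

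Now use the filtration of Lemma~\ref{key}. A component $V$ of $W$ of complexity greater than $c$ is not exhausted, by Lemma~\ref{exhausted}. So every component of $V_0$ has smaller complexity than $V$. For the other components the complexity does not increase. After at most $\dim W$ such steps, all components have complexity at most $c$.

If $c=0$ we make one more step. There are now finitely many orbits. The nonnegative toric valuations of a component are twists of its trivial valuation, so they are lc. Every orbit closure is the center of one of them, and hence also of the lc places close to it. By (F2), Lemma~\ref{subdivide} applies. It gives a minimum of lc valuations $u$ with finitely generated Rees algebra. Lift its generators to elements $g_it^{-a_i}$, and choose lc places $v_u\le u$ with $v_u(g_i)\ge a_i$. Then $\min_uv_u$ is a log canonical filtration which induces the filtration of Lemma~\ref{subdivide}.

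We have obtained rings $A_0=\cO(W),A_1,\dots,A_k$, each the graded ring of a filtration of the previous one. Choose generators of $A_k$ which are eigenfunctions of positive degree; if $c=0$, choose them in the basis of Lemma~\ref{subdivide}. Lift them successively to eigenfunctions in $A_{k-1},\dots,A_0$. Since the graded pieces have finite dimension, the lifts generate $A_i$, and the filtration of $A_i$ is induced by their values $a^{(i)}$ through the surjection $S\to A_i$. The same is then true for the quotients of $A_i$. So each step replaces a homogeneous ideal by its initial ideal for the weight $w_i=N\deg-a^{(i)}$, where $N\gg0$.

Finally, $\init_{w''}(\init_{w'}(J))=\init_{Nw'+w''}(J)$ for $N\gg0$ \cite[Proposition 1.13]{Stu}. So one weight $w$ performs all the steps for the finitely many ideals $J$. The assertions follow from Lemmas~\ref{rees}, \ref{slc} and \ref{subdivide}.
\end{proof}

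\begin{theorem}\label{main}
Let $(R,B)$ be Calabi--Yau of coregularity $c$. There are a graded presentation $R=S/I$ and a weight vector $w$ such that:
\begin{enumerate}
\item[$1)$] $W^*=\Spec S/\init_w(I)$ has a torus action of complexity at most $c$ on every component. It carries an slc pair $(W^*,B^*)$ with $m(K_{W^*}+B^*)\sim0$, and $B^*=0$ if $B=0$.
\item[$2)$] If $J=I$, or if $J\supseteq I$ is the ideal of a union of lc centers, then $S/\init_w(J)$ is reduced and Du Bois, $S[t]/\hom_w(J)$ is fiber-full, and
$$\dim_\C H^i_\mm(S/J)_j=\dim_\C H^i_\mm(S/\init_w(J))_j\quad\text{for all }i,j.$$
\item[$3)$] If $c=0$, all these ideals $\init_w(J)$ are binomial.
\end{enumerate}
\end{theorem}

\begin{proof}
The variety $Y=\Spec R$ is a Calabi--Yau $\Gm$-pair, and every center contains the vertex $o$. The twist of the trivial valuation by the degree is an lc place with center $o$. By (F3), a stratum over $o$ contains one of dimension $c$. Apply Proposition~\ref{general} with $W=Y$. The rings $S/\init_w(J)$ are Du Bois by (F2). A Du Bois special fiber is cohomologically full, and this gives the flatness of the $\Ext$ modules and the equality of Hilbert functions; see \cite{KK20}, \cite[Section 2]{CV} or \cite[Section 3]{Yu}.
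\end{proof}

\section{Applications}

We begin by showing that the hypothesis of the main theorem is necessary for quasi-Gorenstein rings with $a$-invariant zero.

\begin{theorem}\label{converse}
Let $R$ be a normal graded domain of dimension $n\ge2$ with $\omega_R\cong R$ as graded modules. The following are equivalent:
\begin{enumerate}
\item[$1)$] $R$ is log canonical of coregularity zero.
\item[$2)$] For some graded presentation $R=S/I$ and some $w$, the ring $A=S/\init_w(I)$ is Du Bois, and a torus of graded automorphisms acts on $\Spec A$ with finitely many orbits.
\end{enumerate}
In particular, $1)$ holds if $I$ has a square-free initial ideal.
\end{theorem}

\begin{proof}
The implication $1)\Rightarrow2)$ is part of Theorem~\ref{main}. Assume 2) and put $M=S[t]/\hom_w(I)$, so that $M[t^{-1}]\cong R[t^{\pm1}]$. By \cite{KS}, $M$ is Du Bois along $t=0$, and hence everywhere since it has a positive grading. So $R$ is Du Bois. A normal Du Bois variety with Cartier canonical divisor is lc \cite{GK}.

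Let $\Omega$ be a generator of $\omega_R$ of degree zero, and give $t$ degree zero. The degree zero part of $\omega_M$ is generated over $\C[t]$ by $t^k\Omega\wedge dt$ for some $k\in\Z$. The residue embeds $\omega_M/t\omega_M$ in $\omega_A$. So the residue $\Omega_A$ of $t^k\Omega\wedge\dlog t$ is a nonzero element of $[\omega_A]_0$. It has weight $k$ for the action of $\Gm$ defined by $w$.

The space $[\omega_A]_0$ is dual to $H^{n-1}(\Proj A,\cO)$. The scheme $\Proj A$ is Du Bois by the splitting criterion of \cite{Kov}, so this group is a quotient of $H^{n-1}(\Proj A,\C)$. Connected groups act trivially on the latter. Hence $k=0$, and $\Omega_A$ is invariant under the torus in 2).

It follows that $\Omega\wedge\dlog t$ has a simple pole along some component $Z$ of $\Spec A$. Its residue there is a nonzero multiple of $\dlog z_1\wedge\dots\wedge\dlog z_n$, where the $z_i$ are coordinates on the dense orbit. Take a smooth proper model of $\Spec M$, equivariant for both gradings, which contains $Z$ birationally and on which the divisor of the form has simple normal crossings. The residue has a monomial valuation of rational rank $n$ and log discrepancy zero. So $n$ of its simple poles meet at a point of $Z$, and $n+1$ simple poles of $\Omega\wedge\dlog t$ meet there.

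Take a monomial valuation at this point whose weights, together with $1$, are $\Q$-linearly independent. Restrict it to the fraction field of $R$ and twist by a large multiple of the degree. By Remark~\ref{twist} we get a valuation centered on $\Spec R$, of rational rank $n$ and log discrepancy zero. Its center on a dlt model is a stratum of dimension zero.
\end{proof}

\begin{remark}
If $R$ is Gorenstein and satisfies these conditions, the binomial ring of Theorem~\ref{main} is Gorenstein as well. Indeed, it is Cohen--Macaulay by fiber-fullness, and its canonical module is free.
\end{remark}

We turn to families. Consider a projective family of $d$-dimensional manifolds with trivial canonical bundle over a punctured smooth curve, with a relatively ample line bundle. After a finite base change, and after replacing the line bundle by a power, it extends over the puncture $0$ to a polarized family $\cX$ such that $(\cX,X_0)$ is lc and $K_\cX\sim0$ near $X_0$ \cite{KX}. The family is \tbs{maximally degenerate} if a dlt model of $(\cX,X_0)$ has a stratum of dimension zero, that is, if its dual complex has dimension $d$.

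\begin{theorem}\label{families}
Let $\cX\to C$ be a flat projective morphism with connected fibers of positive dimension, from a normal variety to a smooth curve. Let $\cL$ be relatively ample and let $0\in C$. Suppose that $(\cX,X_0)$ is lc, that $K_\cX\sim0$, and that a dlt model has a stratum of dimension zero over $0$. Then, after shrinking $C$ and making a finite base change, there is a flat projective family $\cX'$ such that:
\begin{enumerate}
\item[$1)$] $\cX'$ agrees with $\cX$ outside $0$, and a power of $\cL$ extends to a relatively ample line bundle on $\cX'$.
\item[$2)$] The special fiber of $\cX'$ is $\Proj A$, where $A$ is a reduced binomial ring which is slc, has $\omega_A\cong A$, and has finitely many orbits under a torus.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume that $C$ is affine and that $0$ is the divisor of a function $\tau$. Put $R=\bigoplus_jH^0(\cX,\cL^j)$, $Y=\Spec R$ and $W=\{\tau=0\}$. The total space of $\cL^{-1}$, with boundary the zero section plus the fiber over $0$, is lc and crepant over $(Y,W)$. So $(Y,W)$ is a Calabi--Yau $\Gm$-pair with $m=1$. The zero section provides a stratum of dimension zero over the vertex of $W$. By (F6), $W$ is a Calabi--Yau fiber with empty boundary. Proposition~\ref{general} gives $\cO(W)=S/I$ and $w$ such that $A=S/\init_w(I)$ has the properties in 2).

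It remains to realize $A$ as a limit of the given family. Lift the variables $x_i$ of $S$ to homogeneous elements of $R$. After shrinking $C$, they generate $R$ over $\cO(C)$. Choose homogeneous $g_1,\dots,g_r\in I$ whose initial forms generate $\init_w(I)$, and lift them to relations $g_j+\tau h_j$ of $R$. Make the base change $\tau=s^N$, and let $R'$ be the algebra generated over the new base by the elements $y_i=s^{w_i}x_i$. It is flat and agrees with $R$ outside $s=0$. It satisfies the relations
$$s^{w(g_j)}g_j(s^{-w}y)+s^{N+w(g_j)}h_j(s^{-w}y)=0.$$
For $N\gg0$ these are regular at $s=0$ and specialize to the initial forms of the $g_j$. So $R'/(s)$ is a quotient of $A$. The two rings have the same Hilbert function, hence they are equal. Take $\cX'=\Proj R'$.
\end{proof}

Finally we return to square-free initial ideals.

\begin{theorem}\label{sqfree}
Let $(R,B)$ be Calabi--Yau of coregularity zero, and let $W^*$ be the limit constructed in Theorem~\ref{main}.
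\begin{enumerate}
\item[$1)$] If the components of $W^*$ are normal, then $R$ has a graded presentation and a monomial order for which its defining ideal, and the ideals of all unions of lc centers, have square-free initial ideals.
\item[$2)$] If $m=1$, the components of $W^*$ are regular in codimension one.
\item[$3)$] If $m=1$ and $\dim R\le3$, the conclusion of $1)$ holds for a standard graded presentation of some Veronese subring of $R$.
\end{enumerate}
\end{theorem}

\begin{proof}
1) Apply Lemma~\ref{subdivide}, part 2), to $W^*$ and compose the degenerations as in Proposition~\ref{general}. Then refine the weight to a monomial order.

2) Suppose that a component $V$ is singular along an orbit closure $V_1$ of codimension one. Then $W^*$ has a node along $V_1$, and both branches belong to $V$. The toric variety $\overline V$ has only one divisor over $V_1$. This divisor is therefore a double cover of $V_1$, and the covering involution is the translation by an element of the torus. The residue of the invariant form $\Omega_{W^*}$ is fixed by this translation. But at a node, the residue of a generator of the canonical sheaf is nonzero and changes sign when the branches are exchanged. This is a contradiction.

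3) Let $V$ be a component, with weight monoid $\Gamma_V$ and cone $\sigma_V$. By (F2), $V$ is seminormal. So in the relative interior of each face of $\sigma_V$, the monoid $\Gamma_V$ contains all points of the lattice generated by its elements in that face \cite{BLR}. For a facet, this lattice is saturated in $\Z\Gamma_V$, by 2). Hence the missing lattice points of $\sigma_V$ all lie on its rays.

Let $e$ be a common multiple of the degrees of the generators of $\Gamma_V$ on these rays, for all $V$. No missing point has degree divisible by $e$. So the $e$-th Veronese subring of $\cO(W^*)$, which is a degeneration of $R^{(e)}$, has normal components. The slice of $\Sigma$ in degree $e$ is a complex of lattice polytopes. By the Knudsen--Mumford--Waterman theorem \cite[Chapter III]{KKMS}, some dilation of it has a projective unimodular triangulation. Use this triangulation in the proof of Lemma~\ref{subdivide}, for the corresponding Veronese subring.
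\end{proof}

The argument for 3) does not extend to higher dimension.

\begin{example}\label{twisted}
Let $A$ be the ring of invariants of $\C[x_1,\dots,x_4,y,z]/(x_1x_3,x_2x_4)$ under the involution
$$x_1\leftrightarrow x_3,\qquad x_2\leftrightarrow x_4,\qquad y\mapsto-y,\qquad z\mapsto z.$$
The involution is free in codimension one and preserves the logarithmic volume form. So $\Spec A$, with the image of $\{yz=0\}$ as boundary, is an slc Calabi--Yau union of toric varieties with $m=1$. The coordinate ring of one component contains $x_1$, $x_1y$, $y^2$ and $z$, but none of the elements $yz^j$. Hence no Veronese subring of it is normal.
\end{example}

So normality is not a formal consequence of the properties listed in Theorem~\ref{main}. It remains open whether every normal Gorenstein ring satisfying the conditions of Theorem~\ref{converse} has a square-free initial ideal in some presentation, possibly through a degeneration which is not log canonical.

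\end{document}
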